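\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{Critical frequencies and vortex arrays\\ in a rotating cigar-shaped condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of the three-dimensional Gross-Pitaevskii energy of a rotating condensate, in a limit of strong interactions and strong elongation. For every fixed $N$ we determine the frequency at which the $N$-th vortex line appears, including its constant term and the correction due to bending. We also obtain the length of each line, the angular momentum, and the pattern formed by the vortices in a cross section. The results are proved without any assumption on the shape or the symmetry of the wave function.
\end{abstract}

\noindent{\bf Pacs:} 03.75.Lm, 67.85.De

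\section{Introduction}

A superfluid responds to rotation by admitting quantized vortex lines, and in a dilute condensate this response can be both imaged and computed. Madison, Chevy, Wohlleben and Dalibard stirred a cigar-shaped rubidium condensate with a laser beam. They saw one vortex above a critical frequency, and ordered arrays of up to eleven vortices at faster rotation \cite{Madison}. They compared their threshold with the equilibrium frequency of a straight vortex \cite{Lundh},
\begin{equation}
\Omega=\frac{5\hbar}{2mR_\perp^2}\,\ln\frac{0.671\,R_\perp}{\xi},
\label{LPS}
\end{equation}
where $R_\perp$ is the transverse Thomas-Fermi radius and $\xi$ the central healing length.

Two points have become clear since then. The measured threshold reflects a dynamical instability, and lies above the equilibrium one \cite{Sinha}. Moreover, the equilibrium vortex of an elongated cloud is bent \cite{Garcia,Riviere,Modugno}, as was later observed \cite{Rosenbusch}. Thus (\ref{LPS}) is not the equilibrium threshold of a cigar.

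Here we find this threshold, and all the following ones. With $\beta=\omega_z/\omega_\perp$ and $\Lambda=\ln(R_\perp/\xi)$, the $N$-th line enters the ground state at
\begin{equation}
\Omega_N=\frac{2\hbar}{mR_\perp^2}\left[\Big(1+\Big(\frac{(1+\sqrt2)\beta}{5}\Big)^{2/3}\Big)\Lambda+(N-1)\ln\Lambda+\ln\frac{0.888\,{\cal D}_{N-1}}{{\cal D}_N}\right],
\label{main}
\end{equation}
with an error in the bracket that tends to zero in the limit specified below. The ${\cal D}_N$ are pure numbers, explicit for $N\le9$.

\section{Vortex lines in an elongated condensate}

We measure lengths in units of $R_\perp$ and frequencies in units of $\hbar/mR_\perp^2$. Let $\varepsilon=\xi/R_\perp=e^{-\Lambda}$, and let $(r,\varphi,z)$ be cylindrical coordinates, with $x'=(x,y)$. Put
\[
V=r^2+\beta^2z^2,\qquad \rho=(1-V)_+,\qquad M=\int\rho=\frac{8\pi}{15\beta}.
\]
A ground state minimizes
\[
E_\Omega(\psi)=\int_{\mathbb R^3}\frac12|\nabla\psi|^2+\frac{V|\psi|^2+\frac12|\psi|^4}{2\varepsilon^2}-\Omega\,j(\psi),
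\qquad j(\psi)={\rm Im}(\bar\psi\,\partial_\varphi\psi),
\]
under the constraint $\int|\psi|^2=M$. Its angular momentum per atom is $L=M^{-1}\int j(\psi)$. We write $\eta$ for the positive minimizer of $E_0$.

The two-dimensional version of this problem is well understood. It was analysed variationally by Castin and Dum \cite{Castin}. Ignat and Millot proved that vortices appear one by one, and derived their interaction energy \cite{Ignat}.

In three dimensions, Aftalion and Rivi\`ere proposed an energy for a single line \cite{Riviere}. Within that model Aftalion and Jerrard showed that the first vortex of a cigar is bent, and placed its threshold between $2\Lambda$ and $\frac52\Lambda$ \cite{AJ}. Modugno, Pricoupenko and Castin explained the bending by regarding the cigar as a stack of planar condensates, with a line that leaves the axis where the local planar threshold exceeds $\Omega$ \cite{Modugno}. Our result confirms this picture.

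The rigorous derivations from $E_\Omega$ that we know of \cite{Jerrard,Baldo} hold at leading order in $\Lambda$. They do not distinguish $\Omega_N$ from $\Omega_1$, and do not resolve the pattern. The closest results at the next order concern other models: nearly parallel filaments in a homogeneous cylinder \cite{Contreras}, and the successive critical fields of a superconductor of fixed shape under a nondegeneracy condition \cite{Roman}.

To state the result, let $\Phi$ be the radial vortex of degree one, which solves $\Delta\Phi+(1-|\Phi|^2)\Phi=0$ in the plane. Define
\[
G_\varepsilon(v;U)=\int_U\frac12|\nabla v|^2+\frac{(1-|v|^2)^2}{4\varepsilon^2},\qquad
\gamma=\lim_{R\to\infty}\big[G_1(\Phi;B_R)-\pi\ln R\big].
\]
The known numerical value is $e^{\gamma/\pi}\simeq1.464$, so that $e^{\gamma/\pi-1/2}\simeq0.888$. For $n$ points in the plane let
\[
W(X)=\sum_j|X_j|^2-\sum_{i\ne j}\ln|X_i-X_j|,\qquad W_n=\min W .
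\]
By scaling, $W_n=\frac12n(n-1)-\ln{\cal D}_n$. Here ${\cal D}_n$ is the maximum of $\prod_{i<j}|X_i-X_j|^2$ under the constraint $\sum|X_j|^2=\frac12n(n-1)$, and ${\cal D}_0={\cal D}_1=1$. Set
\[
e_n=\tfrac12n(n-1)\ln\Lambda+\frac{n\gamma}{\pi}-\frac{n^2}{2}+W_n,\qquad \nu_N=e_N-e_{N-1},
\]
\[
A=\frac{2(1+\sqrt2)}{15},\qquad t_0=\Big(\frac{3A\beta}{2}\Big)^{1/3},\qquad
\Omega_N=2\big[(1+t_0^2)\Lambda+\nu_N\big].
\]
This is the frequency (\ref{main}). When $\Omega>\Omega_N$ we put
\[
t_N=\Big(t_0^2+\frac{\Omega-\Omega_N}{2\Lambda}\Big)^{1/2}.
\]
The natural length of a line is $\ell=(t_0+\Lambda^{-1/2})/\beta$.

The vorticity of a planar field $v$ is $Jv=\frac12\,{\rm curl}\,{\rm Im}(\bar v\nabla v)$, and a unit vortex at $a$ corresponds to $\pi\delta_a$. We use the norm $\|\sigma\|_U=\sup\int\phi\,d\sigma$, where $\phi$ vanishes on $\partial U$ and $|\nabla\phi|\le1$.

\medskip\noindent{\bf Theorem.} {\it Fix $\alpha>3/4$ and an integer $K\ge1$. There is $c>0$ such that the following holds as $\varepsilon\to0$, uniformly for
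\[
\Lambda^{-K}\le\beta\le\Lambda^{-\alpha},\qquad |\Omega-\Omega_1|\le K\ln\Lambda .
\]
The index $N$ runs from $1$ to $K+1$.

\smallskip\noindent(i) The ground state energy is
\begin{equation}
\min E_\Omega-\min E_0=-\frac{4\pi\Lambda}{3\beta}\sum_{\Omega_N<\Omega}(t_N^3-t_0^3)+O(\Lambda^{-c}\ell).
\label{energy}
\end{equation}
Assume now that $|\Omega-\Omega_N|\ge1/K$ for all $N$, and let $\psi=\eta u$ be any ground state.

\smallskip\noindent(ii) Let $n(z)$ be the number of $N$ with $\Omega_N<\Omega$ and $\beta|z|<t_N$. For all $|z|<1/(2\beta)$ outside a set of measure $O(\Lambda^{-c}\ell)$, there are points $a_1,\dots,a_{n(z)}$ such that
\[
\Big\|Ju(\cdot,z)-\pi\sum_j\delta_{a_j}\Big\|_{\{r<\Lambda^{-1/4}/2\}}\le\Lambda^{-2},\qquad
W(\sqrt\Lambda\,a)\le W_{n(z)}+O(\Lambda^{-c}).
\]
(iii) The angular momentum per atom is $L=\frac{15}{8}\sum_{\Omega_N<\Omega}t_N+O(\Lambda^{-c}\beta\ell)$.}

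\medskip
In words, the $N$-th line runs along the axis for $|z|<t_N/\beta$, and the lines are nested. Under the assumption of (ii) each half-length $t_N/\beta$ is at least a constant times $\ell$, so the exceptional heights are a vanishing fraction of every line. The bending correction $t_0^2\Lambda$ is of order one when $\beta\sim\Lambda^{-3/2}$, and diverges for larger $\beta$. In the latter case a line appears with half-length $t_0/\beta$ at once, and $L$ jumps by $15t_0/8$.

Finding ${\cal D}_n$ is Mordell's discriminant problem. Its solution is the regular $n$-gon for $n\le5$ \cite{Wang}, and the regular $(n-1)$-gon with its center for $6\le n\le9$, by the computer-assisted work \cite{Ji}. Thus
\[
{\cal D}_n=n^n\Big(\frac{n-1}{2}\Big)^{n(n-1)/2}\ (2\le n\le5),\qquad
{\cal D}_n=(n-1)^{n-1}\Big(\frac n2\Big)^{n(n-1)/2}\ (6\le n\le9).
\]
The theorem does not depend on these results. Combined with them, (ii) shows that the centered hexagon and heptagon seen in \cite{Madison} are the cross sections of the ground states with seven and eight lines.

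In the proof we may take $\alpha\le1$. Positive constants $c,C$ depend only on $\alpha,K$ and may change from line to line. We write
\[
\Omega=2(\Lambda+\kappa),\qquad \delta=\Lambda^{-1/2},\qquad T=2\Lambda^{-\alpha/3}.
\]
Then $t_N^2=(\kappa-\nu_N)/\Lambda$, and
\begin{equation}
t_0\le T/2,\quad \beta\le T^3,\quad |\kappa|\le\Lambda T^2/2,\quad T^2\ln\Lambda\le\delta\Lambda^{-c},\quad \ell\ge\Lambda^{1/2+c}.
\label{small}
\end{equation}
The last two inequalities are where $\alpha>3/4$ is used.

\section{Decomposition of the condensate into leaves}

We first replace the true density $\eta^2$ by $\rho$. Let
\[
F(u)=\int_{V<1}\frac\rho2|\nabla u|^2+\frac{\rho^2(1-|u|^2)^2}{4\varepsilon^2}-\Omega\,\rho\,j(u).
\]

\noindent{\bf Lemma 1.} {\it (a) If $\psi=\eta u$ is a ground state and $k=(1-\varepsilon^{1/4})^{1/2}$, then
\[
F(u(k\,\cdot))\le\min E_\Omega-\min E_0+O(\varepsilon^c).
\]
(b) If $|u|\le1$ and $\int_{V<3}|\nabla u|^2+\varepsilon^{-2}(1-|u|^2)\le\Lambda^C$, then $\min E_\Omega-\min E_0\le F(u)+O(\varepsilon^c)$.}

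\medskip\noindent{\it Proof.} Up to an additive constant, $E_0$ equals
\[
\tilde E(\psi)=\int\frac12|\nabla\psi|^2+\frac{(|\psi|^2-\rho)^2}{4\varepsilon^2}+\frac{(V-1)_+|\psi|^2}{2\varepsilon^2}.
\]
A normalized multiple of $\min(\sqrt\rho,\rho/\sqrt\varepsilon)$ has $\tilde E\le\Lambda^C$. Also $\Omega|j(\psi)|\le\frac14|\nabla\psi|^2+\Omega^2r^2|\psi|^2$ and $r^2\le1+(V-1)_+$. Hence ground states exist, and
\begin{equation}
\tilde E(\eta)+\tilde E(\psi)+\Omega\int|j(\psi)|\le\Lambda^C .
\label{apriori}
\end{equation}

The function $\eta$ solves $\varepsilon^2\Delta\eta=(V+\eta^2-\lambda)\eta$ for some $\lambda$. Consider a ball $B(x_0,d)$ and a number $a\ge0$. If $\lambda-V\le a^2$ in the ball, then $a+3\varepsilon d/(d^2-|x-x_0|^2)$ is a supersolution, so $\eta(x_0)\le a+3\varepsilon/d$. If $\lambda-V\ge a^2$ in the ball, then multiples of the first Dirichlet eigenfunction of height at most $(a^2-\pi^2\varepsilon^2/d^2)^{1/2}$ are subsolutions, so $\eta(x_0)^2\ge a^2-\pi^2\varepsilon^2/d^2$.

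Taking $d=\sqrt\varepsilon$ and comparing with (\ref{apriori}) gives $\lambda=1+O(\sqrt\varepsilon)$. Taking also $d=c\sqrt V$ far from the cloud, we obtain
\begin{equation}
|\eta^2-\rho|\le C\sqrt\varepsilon\quad(V\le3),\qquad \eta\le C\varepsilon/\sqrt V\quad(V\ge2).
\label{eta}
\end{equation}
For normalized $\eta u$, the splitting of Lassoued and Mironescu \cite{Lassoued} reads
\begin{equation}
E_\Omega(\eta u)-E_0(\eta)=\int\frac{\eta^2}2|\nabla u|^2+\frac{\eta^4(1-|u|^2)^2}{4\varepsilon^2}-\Omega\,\eta^2j(u).
\label{split}
\end{equation}

For a ground state, all three terms are $O(\Lambda^C)$ by (\ref{apriori}). Replace $\eta^2$ by $\rho_1=(\rho-\varepsilon^{1/4})_+\le\eta^2$. The first two terms decrease. The third changes by at most
\[
\Omega\Big(\int\eta^2|\nabla u|^2\Big)^{1/2}\Big(\int(1-\rho_1/\eta^2)^2\,r^2|\psi|^2\Big)^{1/2}=O(\varepsilon^c).
\]
Indeed $1-\rho_1/\eta^2\le C\varepsilon^{1/8}$ where $\rho>\varepsilon^{1/8}$, and by (\ref{apriori}) the integral of $r^2|\psi|^2$ over the remaining region is $O(\varepsilon^c)$. The dilation by $k$ turns $\rho_1$ into $k^2\rho$ and multiplies each term by $1+O(\varepsilon^{1/4})$. This proves (a).

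For (b), cut $u$ off smoothly between $V=2$ and $V=3$. The mass of $\eta u$ is then $M-O(\varepsilon^2\Lambda^C)$, so normalizing changes the right side of (\ref{split}) by $O(\varepsilon^c)$. The claim follows from (\ref{eta}). \hfill$\square$

\medskip
Slicing by the planes $z={\rm const}$, as in \cite{Modugno,Contreras}, loses the energy needed to bring a line from the axis to the surface. We use curved leaves instead. They are flat near the axis, and elsewhere they tilt so as to become nearly orthogonal to the cheapest exit path. This is a form of the calibration method.

Put $p=1-r^2$ and define, for $r<1$,
\[
g_0(r)=\max\Big\{1,\ \min\Big(\frac{1-\delta}{p},\frac1\delta\Big)\Big\},\qquad \zeta(r)=\int_0^r\sqrt{g_0^2-1}\,dr'.
\]
Then $\zeta=0$ for $r^2\le\delta$, while $pg_0\le1-\delta$ for $r^2\ge\delta$. Moreover $\zeta'\le Cr/\delta$, $\zeta\le C\ln\Lambda$, and
\begin{equation}
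\int_0^1p^2\zeta'\,dr=\int_0^1p\sqrt{1-p^2}\,dr+O(\delta\ln\Lambda)=A+O(\delta\ln\Lambda).
\label{A}
\end{equation}

The leaves are the surfaces $z=Z(r,s)=s+\chi(s)\zeta(r)$. Writing $t=\beta s$, we take for $\chi$ the odd Lipschitz function with
\[
\chi'(s)=-\frac{t_0^2-t^2}{A}\quad(|t|<t_0),\qquad \chi'(s)=\frac\beta T\quad(T<|t|<2T),
\]
and $\chi'=0$ elsewhere. The definition of $t_0$ says precisely that $\chi(t_0/\beta)=-1$. Thus $|\chi|\le1$, $|\chi'|\le CT^2$, and $\chi=0$ for $|t|\ge2T$. By (\ref{small}), $Z_s=1+O(\delta\Lambda^{-c})$, so the leaves fill the condensate exactly once.

From now on $\rho$ is evaluated on the leaf. For $|t|\le2T$ we have $\beta^2|ZZ_r|\le C\beta Tr/\delta$. Hence on every leaf $\partial_r\rho=-2r(1+O(\delta\Lambda^{-c}))$ where $\rho>0$, and this region is a disc. It follows that
\begin{equation}
P(r):=4\int_r^1\rho Z_s\,r'dr'=\rho^2\big(1+O(\delta\Lambda^{-c})\big).
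\label{P}
\end{equation}

Let $v(x')=u(x',Z(r,s))$ and $g=(1+Z_r^2)^{1/2}\le g_0$. The Cauchy-Schwarz inequality gives $|\nabla u|^2\ge|v_r|^2/g^2+|v_\varphi|^2/r^2$. An integration by parts gives $\int\rho Z_s\,j(v)\,dx'=\frac12\int P\,Jv$. On each leaf we pass to the isothermal coordinate
\[
Y=r\,e^{i\varphi}\exp\int_0^r(g-1)\frac{dr'}{r'} .
\]
We obtain $F(u)\ge\int\cF_s(v)\,ds$, where
\begin{equation}
\cF_s=\cE-(\Lambda+\kappa)\int P\,Jv,\qquad
\cE=\int\Big[\frac w2|\nabla v|^2+\frac{h(1-|v|^2)^2}{4\varepsilon^2}\Big]dY,
\label{leaf}
\end{equation}
with $w=\rho Z_s/g$ and $h=\rho^2Z_sr^2/(g|Y|^2)$. We write $\cE(S)$ for the part of $\cE$ contained in a set $S$. The definitions give the rough bounds
\begin{equation}
r\le|Y|\le C\Lambda^{1/4},\quad \tfrac12\delta\rho\le w\le2\rho,\quad h\ge\Lambda^{-2}\rho^2,\quad |\nabla w|+|\nabla P|\le\Lambda^2 .
\label{rough}
\end{equation}

The net cost of a unit vortex on a leaf is, to leading order, $\pi\cC$ with $\cC=\Lambda w-(\Lambda+\kappa)P$. We now compute it.

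Let $|t|\le2T$ and $r^2\le\delta$. Here the leaf is flat, with $Y=x'$, $w=\rho=1-t^2-r^2$ and $h=\rho^2$. Over the whole leaf, $\rho=(1-t^2-r^2+O(\beta T\ln\Lambda))_+$ and $Z_s=1+\chi'\zeta$. Since $4\int p\zeta r\,dr=\int p^2\zeta'dr$, (\ref{small}) and (\ref{A}) give
\[
P(0)=(1-t^2)^2+A\chi'+O(\Lambda^{-1-c}).
\]
In the flat part $P-\rho^2$ is constant. Therefore
\begin{equation}
\cC=\Lambda r^2(1+O(\delta))-\nu(s)+O(\Lambda^{-c}),\qquad \nu(s):=\kappa-\Lambda t^2+\Lambda A\chi'.
\label{C1}
\end{equation}
By the choice of $\chi$,
\begin{equation}
\nu=\kappa-\Lambda\max(t^2,t_0^2)\quad(|t|<T),\qquad \nu\le-\Lambda T^2/3\quad(T<|t|<2T).
\label{nu}
\end{equation}
The tilt has thus removed the top of the parabola $\kappa-\Lambda t^2$. This is the origin of the shift $t_0^2\Lambda$.

For $|t|\le2T$ and $r^2\ge\delta$ we use (\ref{P}) and $\rho g\le pg_0\le1-\delta$. For $|t|>2T$ we have $w=\rho$ and $P=\rho^2$. In these two cases
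\begin{equation}
\cC\ge\tfrac12\Lambda^{1/2}w\qquad\text{and}\qquad \cC\ge\Lambda T^2w,
\label{C2}
\end{equation}
respectively.

\section{Energy of a single leaf}

We use two known planar estimates.

\smallskip\noindent{\bf Vortex balls} (\cite[Prop.~2.1]{SS} and \cite[Thm.~6.1]{book}, after truncating the modulus at one). Let $U$ be a disc of radius at most $\Lambda$, let $\varepsilon'=\Lambda^{12}\varepsilon$, and assume $G_{\varepsilon'}(v;U)\le\Lambda^{25}$. There are disjoint discs $B_i\subset U$, with centers $a_i$ and total radius at most $\Lambda^{-100}$, and nonzero integers $d_i$, such that
\begin{equation}
G_{\varepsilon'}(v;B_i)\ge\pi|d_i|(\Lambda-C\ln\Lambda),\qquad \Big\|Jv-\pi\sum d_i\delta_{a_i}\Big\|_U\le\Lambda^{-70}.
\label{balls}
\end{equation}

\noindent{\bf Core energy} (\cite{Alicandro} for general $d$, and \cite{Spirn} for $d=1$). Let $D=B(a,\tau)$, fix $d\ge1$, and assume $\|Jv-\pi d\delta_a\|_D\le\vartheta\tau$ with $\vartheta$ and $\varepsilon/\tau$ small. Then
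\begin{equation}
G_\varepsilon(v;D)\ge\pi d\ln(\tau/\varepsilon)+\gamma_d-C(\vartheta+\varepsilon/\tau)^{1/2},
\label{core}
\end{equation}
where $\gamma_1=\gamma$ and $\gamma_d$ is a finite constant.

\smallskip
Call a leaf {\it active} if $|t|<T$ and $\nu\ge-C_0\ln\Lambda$, where $C_0$ is a large constant. By (\ref{nu}), active leaves have $|s|\le C\ell\sqrt{\ln\Lambda}$. Put
\[
f(s)=-\sum_{N\le K+1}(\nu(s)-\nu_N)_+
\]
on active leaves, and $f=0$ on the others. Since $\nu\le\frac K2\ln\Lambda+C$ and $\nu_N=(N-1)\ln\Lambda+O(1)$, the function $f$ is the minimum of $e_n-n\nu$ over any fixed range of $n$ containing $0,\dots,K+1$.

\medskip\noindent{\bf Lemma 2.} {\it We have $\cF_s\ge\pi f(s)-\Lambda^{-c}$ on active leaves, and $\cF_s\ge-\Lambda^{-5}$ on the others. Suppose moreover that $|t|\le2/3$ and $\cF_s\le\pi f(s)+1$. Then there are $n\le C$ points $a_j$ with
\[
\Big\|Jv-\pi\sum_j\delta_{a_j}\Big\|_{\{r^2<\delta\}}\le\Lambda^{-3}.
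\]
On an inactive leaf $n=0$. On an active leaf
\begin{equation}
\cF_s/\pi\ge e_n-n\nu+\big[W(\sqrt\Lambda\,a)-W_n\big]-\Lambda^{-c}.
\label{sharp}
\end{equation}}

\noindent{\it Proof.} Since $f\le0$, we may assume $\cF_s\le1$.

\smallskip\noindent{\it Step 1: vortex balls.} We have $\int\rho Z_s|v|^2dx'\le C(1+\varepsilon\cE^{1/2})$. The rotation term is therefore at most $C\Lambda\cE^{1/2}(1+\varepsilon\cE^{1/2})^{1/2}\le\cE/2+C\Lambda^2$. Hence $\cE\le C\Lambda^2$.

By (\ref{P}) and (\ref{rough}), $\min(P,\Lambda^{-20})\le\Lambda^{-9}w$. As $|Jv|\le\frac12|\nabla v|^2$, replacing $P$ by $(P-\Lambda^{-20})_+$ changes $\cF_s$ by $O(\Lambda^{-6})$. On the disc $U=\{P>\Lambda^{-20}\}$ we have $w\ge\Lambda^{-11}$ and $h\ge\Lambda^{-24}w$. So (\ref{balls}) applies, and gives
\begin{equation}
\cF_s\ge\cE\big(U\setminus\textstyle\bigcup B_i\big)+\sum b_i-\Lambda^{-5},
\label{basic}
\end{equation}
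where $b_i=\cE(B_i)-\pi(\Lambda+\kappa)d_i(P(a_i)-\Lambda^{-20})$. The weight $w$ is almost constant on $B_i$, so
\[
b_i\ge\pi d_i\big(\cC-Cw\ln\Lambda\big)(a_i)\quad(d_i>0),\qquad b_i\ge|d_i|\,w(a_i)\Lambda\quad(d_i<0).
\]

On an inactive leaf, (\ref{C1})--(\ref{C2}) give $b_i\ge|d_i|w(a_i)\ln\Lambda$ if $C_0$ is large. This proves both claims for such leaves.

On an active leaf, call $B_i$ {\it central} if $d_i>0$ and $|a_i|\le\Lambda^{-1/3}$. The same estimates give
\begin{equation}
b_i\ge-Cd_i\ln\Lambda\quad\text{(central)},\qquad b_i\ge|d_i|\,w(a_i)\Lambda^{1/3}\quad\text{(otherwise)}.
\label{bi}
\end{equation}

\noindent{\it Step 2: energy of the flow.} Let $H$ vanish outside $\{w\ge\Lambda^{-1/4}\}$ and satisfy $|\nabla H|\le\Lambda^5$. We have
\[
2\int H\,Jv=-\int\nabla^\perp H\cdot{\rm Im}(\bar v\nabla v),
\]
and the integrand on the right is bounded by $\frac w2|\nabla v|^2+|v|^2|\nabla H|^2/(2w)$. Its integral over $\bigcup B_i$ is negligible, since the total radius is $\Lambda^{-100}$. Replacing $|v|^2$ by $1$ costs $O(\varepsilon\Lambda^C)$. By (\ref{balls}),
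\begin{equation}
\cE\big(\{\nabla H\ne0\}\setminus\textstyle\bigcup B_i\big)\ge2\pi\sum d_iH(a_i)-\displaystyle\int\frac{|\nabla H|^2}{2w}-\Lambda^{-5}.
\label{dual}
\end{equation}

\noindent{\it Step 3: the number of vortices is bounded.} Let $n\le C\Lambda$ be the total degree of the central balls. Let $n'=\sum|d_i|$ over the other balls with $|a_i|<1/2$. Note that $w\ge1/2$ for $|Y|<1/2$. If $n'>n/4$, then (\ref{basic}) and (\ref{bi}) contradict $\cF_s\le1$. So $n'\le n/4$.

Put $L_*=\ln(\Lambda^{1/3}/2)$ and apply (\ref{dual}) with $H=\frac n2\min\{\ln_+(1/(2|Y|)),L_*\}$. Its right side is at least $\pi nL_*(n/2-n')-1\ge\pi L_*n^2/4-1$. Hence
\[
\frac\pi4L_*n^2-Cn\ln\Lambda+\sum_{\rm noncentral}b_i\le3 .
\]
Thus $n\le C$, and by (\ref{bi}) every noncentral ball lies in $\{w<\Lambda^{-1/4}\}$. We drop the positive terms $b_i$ of these balls.

\smallskip\noindent{\it Step 4: the constant term.} There are boundedly many central balls. By the pigeonhole principle there is $\tau\in[\Lambda^{-4},\Lambda^{-3}]$ such that no two of their centers are at a distance between $\tau\Lambda^{-c}$ and $\tau\Lambda^c$. Group together the centers closer than $\tau\Lambda^{-c}$. We now write $a_j$ for one center in each group, $d_j$ for the degree of the group, and $D_j=B(a_j,\tau)$. We bound the energy in three disjoint regions.

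On $D_j$ we have $w=w(a_j)(1+O(\tau))$ and $h/w=1+O(\delta)$. With $X_j=\sqrt\Lambda\,a_j$, (\ref{core}) and (\ref{C1}) give
\begin{equation}
\cE(D_j)-\pi(\Lambda+\kappa)d_jP(a_j)\ge\pi d_j\big(|X_j|^2-\nu+\ln\tau\big)+\gamma_{d_j}-\Lambda^{-c}.
\label{r1}
\end{equation}

In the flat disc $|Y|^2<\delta$, where $w=1+O(\delta)$, consider the Green potential
\[
H_0=\sum_jd_j\ln\frac{|\delta-\bar a_jY|}{\sqrt\delta\,|Y-a_j|}.
\]
On $\partial D_j$ it equals $H_j+O(\Lambda^{-c})$, where
\[
H_j=d_j\ln\frac{\sqrt\delta}{\tau}+\sum_{i\ne j}d_i\ln\frac{\sqrt\delta}{|a_i-a_j|}.
\]
Define $H$ by truncating $H_0$ in $B(a_j,2\tau)$ at the level $\min_{\partial D_j}H_0$, and extending by zero outside the flat disc. Since $H_0$ is superharmonic, $H$ is constant on each $D_j$. Green's formula gives $\int|\nabla H|^2\le2\pi\sum d_jH_j+\Lambda^{-c}$. So (\ref{dual}) yields
\begin{equation}
\cE\big(\{|Y|^2<\delta\}\setminus\textstyle\bigcup D_j\big)\ge\pi\sum d_jH_j-\Lambda^{-c}.
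\label{r2}
\end{equation}

Finally, consider the annulus $S$ between $r^2=\delta$ and $p=\Lambda^{-1/10}$. There $w\ge p^2/2\ge\Lambda^{-1/4}$. Take $H$ radial, with $dH/d|Y|=-nw/|Y|$ on $S$, constant inside and zero outside. As $d|Y|/|Y|=g\,dr/r$, (\ref{dual}) gives
\begin{equation}
\cE(S)\ge\pi n^2\int_S\rho Z_s\frac{dr}{r}-\Lambda^{-5}\ge\pi n^2\Big(\ln\frac1{\sqrt\delta}-\frac12\Big)-\Lambda^{-c}.
\label{r3}
\end{equation}

Adding (\ref{r1}), (\ref{r2}) and (\ref{r3}), we find
\begin{align*}
\cF_s/\pi\ge{}&\tfrac12n(n-1)\ln\Lambda-n\nu-\frac{n^2}{2}+\sum_j\frac{\gamma_{d_j}}{\pi}+\sum_j(d_j^2-d_j)\ln\frac1{\tau\sqrt\Lambda}\\
&+\sum_jd_j|X_j|^2-\sum_{i\ne j}d_id_j\ln|X_i-X_j|-\Lambda^{-c}.
\end{align*}
The second line is bounded below. If some $d_j\ge2$, the right side exceeds $f(s)+\ln\Lambda$. Otherwise the inequality is (\ref{sharp}), and the claim on $Jv$ follows from (\ref{balls}). \hfill$\square$

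\medskip
We now integrate over the leaves. By (\ref{nu}),
\[
\int f\,ds=-\frac\Lambda\beta\sum_{\Omega_N<\Omega}\int\big(t_N^2-\max(t^2,t_0^2)\big)_+dt=-\frac{4\Lambda}{3\beta}\sum_{\Omega_N<\Omega}(t_N^3-t_0^3).
\]
The errors in Lemma 2 add up to $O(\Lambda^{-c}\ell\sqrt{\ln\Lambda}+\Lambda^{-5}/\beta)$. With Lemma 1(a), this proves the lower bound in (\ref{energy}).

\section{Arrays of bent vortices and determination of $\Omega_N$}

For the upper bound we construct an array with the same energy. Let $N$ be the number of thresholds below $\Omega$. If $N=0$ we take $u=1$. Otherwise put $z_j=t_j/\beta$ for $j\le N$. By (\ref{small}),
\[
z_j-z_{j+1}=\frac{\nu_{j+1}-\nu_j}{\Lambda\beta(t_j+t_{j+1})}\ge\Lambda^c .
\]
The trial state is even in $z$. It is a product $u=\prod_ju_j$ with
\[
u_j=\Phi(Q_j/\varepsilon),\qquad Q_j=\big(\mu_j(z)(x-a_j^1(z)),\ y-a_j^2(z)\big).
\]
Here $a_j(z)$ is the position of the $j$-th line. The factor $\mu_j$ makes its core circular in the plane orthogonal to the line.

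Each $z_n$ is followed by an exit zone of length $O(\ln\Lambda)$. Outside these zones the $n$ lines still present are straight. They have $\mu_j=1$ and sit at $\Lambda^{-1/2}X^{(n)}$, where $X^{(n)}$ minimizes $W$. The zone that starts at $z_n$ has three parts.

\begin{enumerate}
\item Over a unit length the lines move with slope $O(\Lambda^{-1/2})$, keeping mutual distances at least $c\Lambda^{-1/2}$. Lines $1,\dots,n-1$ go to $\Lambda^{-1/2}X^{(n-1)}$, where they then stay. Line $n$ goes to the point $(C\Lambda^{-1/2},0)$, outside all the others, while $\mu_n$ passes linearly to its initial value $1-O(1/\Lambda)$ in the next part.
\item Line $n$ follows the curve
\[
y=0,\qquad \frac{dx}{dz}=\frac{\sqrt{1-\mu^2}}{\mu},\qquad \mu=\mu_n=\max(1-x^2,\Lambda^{-1/8}),
\]
until $x=3$. This takes a length $O(\ln\Lambda)$.
\item The factor $u_n$ now has a single-valued phase on $r<2$. Over a unit length we interpolate its modulus to $1$ and its phase to $0$.
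\end{enumerate}

We use the standard bounds $|\nabla\Phi(Q)|\le C/(1+|Q|)$ and $0\le1-|\Phi(Q)|^2\le C/(1+|Q|^2)$. They show that Lemma 1(b) applies. They also show that at each height the rotation term of $F$ is
\begin{equation}
-\pi(\Lambda+\kappa)\sum_j\rho(a_j)^2+O(\varepsilon^c),
\label{rot}
\end{equation}
because the phase of $u_j$ has curl $2\pi\delta_{a_j}$. Here and below, $\rho$ is evaluated at height $z$ and $t=\beta z$.

\smallskip\noindent{\it Straight parts.} In a cross section $\rho=(1-t^2-r^2)_+$, with $t\le T$ and $|a_j|\le C\Lambda^{-1/2}$. Up to $O(\Lambda^{-c})$, each vortex has energy $\pi\Lambda\rho(a_j)+\gamma-\pi/2$, and each pair has interaction energy $-2\pi\ln|a_i-a_j|-\pi$. The terms $-\pi/2$ and $-\pi$ come from the part $-r^2$ of the weight. Together with (\ref{rot}), the contribution to $F$ per unit length is
\begin{equation}
\pi\big[e_n+n(\Lambda t^2-\kappa)\big]+O(\Lambda^{-c}).
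\label{straight}
\end{equation}

\noindent{\it Exit zones.} In the zone at $z_n$ we have $\Lambda t^2-\kappa=O(\ln\Lambda)$. The lines near the axis therefore contribute $O(\ln\Lambda)$ per unit length, and the first part of the zone costs $O(\ln\Lambda)$. The third part costs $O(\Lambda^{1/4})$.

In the second part, $|\mu'/\mu|\le C\mu^{-2}$. The gradients of the two components of $Q_n$ are orthonormal, apart from a term of size $|\mu'/\mu||Q_n|$. Hence
\[
|\nabla u_n|\le\varepsilon^{-1}|\nabla\Phi|(Q_n/\varepsilon)\,\big(1+C\mu^{-2}|Q_n|\big).
\]
Also $dx'=dQ_n/\mu$ and $\rho\le\min\{1,\rho(a_n)+C|Q_n|/\mu\}$. Integrating over the cross section gives
\[
\int\frac\rho2|\nabla u_n|^2dx'\le\frac{\pi\Lambda\rho(a_n)}{\mu}+C\mu^{-5}.
\]
The potential term is $O(1/\mu)$, and the cross terms $\int|\nabla u_n||\nabla u_j|\,dx'$ are $O(\mu^{-2}\ln\Lambda)$. Since $\int\mu^{-5}dz\le C\Lambda^{1/2}$, all these errors add up to $O(\Lambda^{1/2}\ln\Lambda)$.

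With $p=(1-x^2)_+$ we have $\rho(a_n)=p+O(T^2)$. By (\ref{rot}) and (\ref{small}), the main contribution of the exit is at most
\[
\pi\Lambda\int\Big(\frac p\mu-p^2\Big)dz+C\Lambda^{1/2}\le\pi\Lambda\int_0^1\frac{p(1-p\mu)}{\sqrt{1-\mu^2}}\,dx+C\Lambda^{1/2}\le\pi\Lambda A+C\Lambda^{1/2}.
\]
In the last step, the integrand equals $p\sqrt{1-p^2}$ where $\mu=p$. It differs from this by $O(\mu^3)$ on the remaining interval, whose length is $O(\mu)=O(\Lambda^{-1/8})$.

\smallskip
Each line has two exits, and $2A=4t_0^3/(3\beta)$. Adding (\ref{straight}) and the exits, we obtain
\begin{align*}
F(u)&\le\pi\sum_{j\le N}\Big[\int_{-z_j}^{z_j}(\nu_j-\kappa+\Lambda t^2)\,dz+2A\Lambda\Big]+C\big(\Lambda^{-c}z_1+\Lambda^{1/2}\ln\Lambda\big)\\
&=-\frac{4\pi\Lambda}{3\beta}\sum_{j\le N}(t_j^3-t_0^3)+O(\Lambda^{-c}\ell).
\end{align*}
With Lemma 1(b), this completes the proof of (i).

To prove (ii), fix an exponent $c$ for which the preceding estimates hold, and apply Lemma 2 to $u(k\,\cdot)$. By (i), $\int(\cF_s-\pi f)_+ds=O(\Lambda^{-c}\ell)$. Hence $\cF_s\le\pi f+\Lambda^{-c/2}$ outside a set of measure $O(\Lambda^{-c/2}\ell)$.

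We also discard the active leaves on which $|\nu-\nu_N|<\Lambda^{-c/4}$ for some $N$. None of these has $|t|<t_0$, because $|\Omega-\Omega_N|\ge1/K$. By (\ref{nu}) their measure is $O(\Lambda^{-c/8}\ell)$. On the remaining active leaves, (\ref{sharp}) forces $n$ to be the minimizer $n(s)$ of $e_n-n\nu$, and it forces $W(\sqrt\Lambda\,a)\le W_n+O(\Lambda^{-c/2})$. The leaves coincide with the planes $z=s$ for $r^2<\delta$, and the dilation by $k=1-O(\varepsilon^{1/4})$ is negligible. This proves (ii).

For (iii), note that $\min E_\Omega$ is concave in $\Omega$ and that $-ML$ is a supergradient. The main term of (\ref{energy}) has derivative $-(\pi/\beta)\sum t_N$. We apply (\ref{energy}) at $\Omega$ and at $\Omega\pm\Lambda^{-c/2}$, with $K+1$ in place of $K$. No threshold is crossed, and each $t_N$ varies by $O(\Lambda^{-1/2-c/4})$. So $ML=(\pi/\beta)\sum t_N+O(\Lambda^{-c/4}\ell)$, which is (iii). \hfill$\square$

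\section{Conclusion}

We have derived the equilibrium thresholds of arrays of any fixed number of vortex lines from the three-dimensional Gross-Pitaevskii energy of a cigar-shaped condensate. We have also obtained the lengths of the lines, their transverse pattern and the angular momentum. The first threshold is asymptotically $4/5$ of the straight-vortex value (\ref{LPS}).

The theorem is asymptotic, and it requires $\beta$ to decrease as $\Lambda$ grows. The trap of \cite{Madison} has $\beta\simeq0.053$, which gives $t_0\simeq0.30$ and $1+t_0^2\simeq1.09$. This is close to the factor $1.08$ found from the line energy in \cite{AJ} for the conditions of the ENS experiment. However, $\Lambda$ is only about 3 in that experiment, so the comparison is indicative. Our result concerns equilibrium, and does not describe the nucleation or the decay of the arrays.

Several questions remain. At fixed $\beta$, the constant term of $\Omega_N$ should involve the nonlocal self-energy of the curved parts of the lines. We have shown that our exit curve attains the optimal energy, but not that the lines of a ground state follow it. Finally, the theorem reduces the eleven-vortex pattern of \cite{Madison} to Mordell's problem for $n=11$, which is left open in \cite{Ji}.

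\end{document}
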